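\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Ss}{\mathbb S}
\newcommand{\hcal}{\mathcal H}
\newcommand{\gcal}{\mathcal G}
\newcommand{\ucal}{\mathcal U}
\newcommand{\ccal}{\mathcal C}
\newcommand{\bcal}{\mathcal B}
\newcommand{\lcal}{\mathcal L}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\phi}{\varphi}

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}
\newtheorem{defn}[theo]{{\sc Definition}}

\title[Uniformly bounded eigenfunctions on spheres]
{Uniformly bounded eigenfunctions and Husimi distributions on spheres}
\author{Claude}
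\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the round sphere of every dimension $m\ge3$ has an orthonormal
basis of real Laplace eigenfunctions whose sup norms are bounded independently
of the eigenvalue. A uniformly bounded eigenbasis therefore does not force a
metric to be flat, which answers a question of Toth and Zelditch. The
eigenfunctions are superpositions of Gaussian beams along families of disjoint
tubes obtained from division algebras. In the complex domain, we prove that
every round sphere, including $\Ss^2$, has an eigenbasis with uniformly bounded
Husimi distributions. We also prove that the holomorphic sections of the powers
of any positive line bundle have uniformly bounded orthonormal bases, as
Bourgain had shown for $\C P^1$ and $\C P^2$.
\end{abstract}

\maketitle
\tableofcontents

The subject of this article is the smallest possible size of a complete system
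of eigenfunctions. Let $(M,g)$ be a closed Riemannian manifold of dimension
$m$, with its volume measure normalized to have mass one, and let
\begin{equation}\label{EIG}
\Delta_g\phi_j=\lambda_j^2\phi_j,\qquad \ip{\phi_i}{\phi_j}=\delta_{ij}
\end{equation}
be an orthonormal basis of eigenfunctions. The local Weyl law gives
\begin{equation}\label{REAL}
1\le\|\phi_j\|_{L^\infty}\le C(1+\lambda_j)^{\frac{m-1}2}.
\end{equation}
When $g$ is real analytic, $\phi_j$ has a holomorphic extension $\phi_j^\C$ to a
Grauert tube $M_\tau$. Zelditch \cite{Z} proved the phase space counterpart of
\eqref{REAL} for the Husimi distributions:
\begin{equation}\label{HUS}
U_j^\tau(\zeta)=\frac{|\phi_j^\C(\zeta)|^2}
{\|\phi_j^\C\|^2_{L^2(\partial M_\tau)}},\qquad
c\le\sup_{\partial M_\tau}U_j^\tau\le C(1+\lambda_j)^{m-1}.
\end{equation}
The round sphere $\Ss^m$ attains both upper bounds, the first with zonal
harmonics and the second with Gaussian beams.

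Much less is known about the lower bounds. On a flat torus, the trigonometric
basis attains the lower bound in \eqref{REAL} up to a constant. Toth and
Zelditch \cite{TZ} asked whether such a basis can exist on a manifold which is
not flat. They showed that, under suitable hypotheses, the joint eigenfunctions
of a quantum integrable Laplacian can be uniformly bounded only in the flat
case. On spheres, the best bound known to us for a complete basis is
$O(\sqrt{\log\lambda_j})$, which is the size of a random spherical harmonic
\cite{V,BL}. Our main result removes the logarithm in all dimensions $m\ge3$. We
write $\hcal_k$ for the space of real spherical harmonics of degree $k$ on
$\Ss^m$, and $d_k$ for its dimension.

\begin{theo}\label{MAIN}
Let $m\ge3$. There is a constant $C_m$ such that, for every $k\ge0$, the space
$\hcal_k$ has an orthonormal basis $\phi_{k,1},\dots,\phi_{k,d_k}$ with
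\[
\|\phi_{k,j}\|_{L^\infty(\Ss^m)}\le C_m,\qquad 1\le j\le d_k .
\]
\end{theo}

Thus in every dimension $m\ge3$ there is a manifold of positive curvature with
a uniformly bounded eigenbasis. The even degrees give one on $\R P^m$, and
tensor products give one on any product of these spaces and flat tori. To our
knowledge these are the first examples which are not flat.

Spheres also attain the lower bound in \eqref{HUS}, with a different basis, and
here dimension two is included.

\begin{theo}\label{HUSTHEO}
Let $m\ge2$. There is an orthonormal basis of real eigenfunctions on $\Ss^m$
such that $\sup_j\sup_{\partial M_\tau}U_j^\tau<\infty$ for every $\tau>0$.
\end{theo}

\subsection{Background and further results}

Theorem \ref{HUSTHEO} is closely related to a problem on holomorphic sections.
Bourgain constructed uniformly bounded orthonormal bases for the homogeneous
holomorphic polynomials on the unit spheres of $\C^2$ \cite{B85} and $\C^3$
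\cite{B16}, and left the higher dimensions open. For a general positive line
bundle, Shiffman \cite{Sh} found uniformly bounded orthonormal systems spanning
a positive proportion of the sections. Marzo and Ortega-Cerd\`a \cite{MO} raised
the proportion to $1-\epsilon$, with a bound depending on $\epsilon$. We obtain
complete bases.

\begin{theo}\label{LINE}
Let $\lcal\to X$ be a positive Hermitian holomorphic line bundle over a compact
complex manifold with a smooth volume form. There is a constant $C$ such that,
for every $k\ge1$, the space $H^0(X,\lcal^k)$ has an orthonormal basis $\{s_j\}$
with $\sup_X|s_j|\le C$ for all $j$.
\end{theo}

The case $\mathcal O(1)\to\C P^n$ is Bourgain's problem in all dimensions.
Theorems \ref{HUSTHEO} and \ref{LINE} both follow from a statement of linear
algebra. Throughout, $\F$ is $\R$ or $\C$.

\begin{theo}\label{FLAT}
Let $B\ge2$, and let $(a_i)$ be a finite family in $\F^N$ such that
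\begin{equation}\label{BESSEL}
|a_i|\le1,\qquad \sum_i|\ip{v}{a_i}|^2\le B|v|^2\quad(v\in\F^N).
\end{equation}
Then $\F^N$ has an orthonormal basis $\{u_j\}$ such that
\[
|\ip{u_j}{a_i}|\le C\sqrt{\frac{\log B}{N}}\qquad\text{for all }i,j,
\]
where $C$ is an absolute constant.
\end{theo}

Theorem \ref{FLAT} does not imply Theorem \ref{MAIN}. Sampling a spherical
harmonic in the real domain takes about $k^m$ points, while
$d_k\asymp k^{m-1}$. So $B$ is of order $k$, and one only recovers the bound
$\sqrt{\log k}$.

\subsection{Outline of the proofs}

Given a seminorm $\|\cdot\|_*$, we define the \emph{cost} of an orthonormal
system $\{u_j\}$ to be $\sum_j\|u_j\|_*^2$. A classical device of Olevskii
converts any orthonormal basis into one whose \emph{largest} squared seminorm is
comparable to the \emph{average} for the original basis (Lemma \ref{HAAR}). For
Theorem \ref{MAIN} it therefore suffices to find a basis of $\hcal_k$ of cost
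$O(d_k)$ in the sup norm.

Put $n=m-1$ and $R=\sqrt k$. A normalized Gaussian beam has height $R^{n/2}$ on
a tube of radius $1/R$ about a great circle. A normalized sum of $R^n$ beams
with disjoint tubes is therefore bounded. Since $d_k\asymp R^{2n}$, we would
like to have an orthonormal basis of beams and to sort it into $O(R^n)$ classes
of disjoint tubes. There are two difficulties.

The first is to find the classes. They have to fill a fixed proportion of the
sphere, and when $m$ is even no linear family of circles does so. In Section
\ref{DIVSECT} we obtain them from the fact that a nonzero element of an order in
a division algebra has determinant at least one in absolute value.

The second is that beams are not orthogonal. In Section \ref{NESTSECT} we
decompose $\hcal_k$ into orthogonal subspaces $W_Q$, indexed by nested cells $Q$
in the space of great circles. If $Q$ has side $L/R$, then $W_Q$ lives in a tube
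of radius $L/R$, and a random basis of $W_Q$ loses only a power of $\log L$. On
the other hand, $W_Q$ is concentrated in phase space near the walls of the
subcells of $Q$. The walls can be chosen transverse to all the families of
circles through a point, and this gains a power of $L$. The costs are then
summable over the scales (Section \ref{MAINSECT}).

For Theorem \ref{FLAT} we choose the basis vectors one at a time, at random. The
danger is that the orthogonal complement of the vectors already chosen may
concentrate on a few of the $a_i$. We prevent this by a lower bound on the
covariance of each new vector, which comes from the Cram\'er--Rao inequality
(Section \ref{FLATSECT}).

\subsection{Related problems and results}

Bounded homogeneous holomorphic polynomials, and hence bounded sequences of
spherical harmonics on odd dimensional spheres, go back to Ryll and Wojtaszczyk
\cite{RW}. Holomorphic polynomials span a subspace of dimension $O(\sqrt{d_k})$,
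so that \cite{B85,B16,Sh,MO} account for a vanishing proportion of each
eigenspace. Han \cite{H22} used sums of Gaussian beams to construct bounded
harmonics on $\Ss^2$, conditionally on the existence of certain point
configurations. For bases with maximal norm growth, see \cite{H26}.

Several of our tools are borrowed. The use of Haar matrices to dilute large
vectors is due to Olevskii \cite{Ol}; see also \cite{OP}. Fourier matrices are
applied to localized sections in \cite{Sh,MO}. Division algebras are a standard
source of well separated matrices in the theory of space-time codes
\cite{SRS,EK}. The existence of one vector as in Theorem \ref{FLAT} belongs to
the discrepancy theory of Spencer and Gluskin \cite{Sp,Gl}, and we claim no
novelty for the use of Fisher information in such problems.

Two questions remain open. We do not know whether Theorem \ref{MAIN} holds on
$\Ss^2$. Also, our construction uses the multiplicities of the sphere, so it
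does not decide whether a manifold on which \emph{all} normalized
eigenfunctions are uniformly bounded must be flat.

\section{Examples illustrating the role of the dimension}

This section is not used in the proofs.

\subsection{Flat tori}
The exponentials on a flat torus have modulus one, but their Husimi
distributions reach the size $\lambda^{(m-1)/2}$ \cite{Z}. Boundedness in the
real domain thus does not imply boundedness in phase space.

\subsection{Spheres of odd and even dimension}
Great circles near a fixed one correspond to the planes
$\{(u,Zu):u\in\R^2\}$, where $Z$ is a real $n\times2$ matrix. Two such circles
are disjoint exactly when $Z-Z'$ has rank two. If $n$ is even, the complex
linear maps $\C\to\C^{n/2}$ form an $n$-dimensional space of matrices whose
nonzero elements have rank two. These are the circles of a Hopf fibration. If
$n$ is odd there is no such space, because the determinant of $Z\mapsto Zu$ on it
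would change sign under $u\mapsto-u$ without vanishing. Lemma \ref{COLOR}
provides a discrete substitute for every $n\ge2$.

\subsection{The two-sphere}
For $n=1$ there are no matrices of rank two, and any two great circles meet.
Both Lemma \ref{SLAB} and Lemma \ref{COLOR} fail in this case.

\section{Gaussian beams: geometry and analysis}\label{BEAMSECT}

We keep the notation $n=m-1$, $R=\sqrt k$, and take $k$ large. This loses
nothing, since any unit vector of $\hcal_k$ has sup norm at most $\sqrt{d_k}$.
Until Section \ref{FLATSECT}, the constants $C,c>0$ depend only on $m$ and may
change from line to line. Let $e_x\in\hcal_k$ be the reproducing kernel, so that
$f(x)=\ip f{e_x}$.

\subsection{Beams and Toeplitz operators}
Let $\gcal$ be the Grassmannian of unoriented $2$-planes in $\R^{m+1}$. It has
dimension $2n$. If $\theta_1,\theta_2\in[0,\frac\pi2]$ are the principal angles
between $\Pi$ and $\Pi'$, we use the rescaled Riemannian distance
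\[
\varrho(\Pi,\Pi')=R\,(\theta_1^2+\theta_2^2)^{1/2}.
\]
With $\dist$ denoting Euclidean distance, $\Pi\mapsto R\dist(x,\Pi)$ is
$1$-Lipschitz for $\varrho$ for each $x\in\Ss^m$.

Given an orthonormal frame $(f_1,f_2)$ of $\Pi$, put $z=f_1+if_2$. Then
$z\cdot z=0$, and
\[
\psi_z(x)=c_k\,(z\cdot x)^k
\]
is a spherical harmonic of degree $k$. Since
$|z\cdot x|^2=1-\dist(x,\Pi)^2$, the normalizing constant satisfies
$c_k^2\asymp R^n$. The real and imaginary parts of $\psi_z$ are orthogonal and
have equal norms. They span a plane in $\hcal_k$ which depends only on $\Pi$.
Let $p_\Pi$ be the orthogonal projection onto it. Then
\begin{equation}\label{HEIGHT}
\|p_\Pi e_x\|^2=2|\psi_z(x)|^2\le CR^ne^{-k\dist(x,\Pi)^2}.
\end{equation}

On harmonic polynomials of degree $k$, the $L^2$ inner product is proportional
to the Fischer product $P(\partial)\overline Q$ \cite[Ch.~5]{ABR}. Hence
$\ip{\psi_z}{\psi_w}=(z\cdot\bar w/2)^k$. If $w$ comes from a frame of $\Pi'$, then
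\begin{equation}\label{ANGLES}
\{|z\cdot\bar w|,\ |z\cdot w|\}=
\{\cos\theta_1+\cos\theta_2,\ |\cos\theta_1-\cos\theta_2|\},
\end{equation}
as one sees by using principal vectors as frames. It follows that
\begin{equation}\label{OVERLAP}
\|p_\Pi p_{\Pi'}\|\le Ce^{-c\varrho(\Pi,\Pi')^2}.
\end{equation}

Let $\nu$ be the invariant measure on $\gcal$ of total mass $d_k/2$. A
$\varrho$-ball of radius $r$ has measure at most $Cr^{2n}$. For
$\Omega\subset\gcal$ define the Toeplitz operator
\[
T_\Omega=\int_\Omega p_\Pi\,d\nu(\Pi).
\]
By Schur's lemma $T_\gcal=I$, and so $0\le T_\Omega\le I$.

\subsection{Charts and transversality}
From here to the end of Section \ref{MAINSECT} we assume $n\ge2$. Matrices of
rank two are then dense in $\R^{n\times2}$, so we may fix a basis
$A_1,\dots,A_{2n}$ of $\R^{n\times2}$ consisting of such matrices. We use
$\ell_a(Z)=\tr(A_a^TZ)$ as linear coordinates.

Each $g\in O(m+1)$ gives a chart $Z\mapsto\Pi_Z=g\{(u,Zu):u\in\R^2\}$. Fix
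finitely many charts such that the images $\ucal_1,\ucal_2,\dots$ of the cube
$\{\max_a|\ell_a|<1\}$ cover $\gcal$. We only use the part
$\max_a|\ell_a|\le2$ of each chart. There $\varrho$ is comparable to $R|Z-Z'|$,
and $\nu$ is comparable to Lebesgue measure in the variable $RZ$. For
$x=g(u,v)\in\Ss^m$ we have
\begin{equation}\label{INCID}
\dist(x,\Pi_Z)\ge c|Zu-v|.
\end{equation}
There is also a constant $c_0>0$ such that
\begin{equation}\label{FAR}
|u|<c_0\quad\Longrightarrow\quad |Zu-v|\ge\tfrac12\ \text{ throughout the chart.}
\end{equation}
A \emph{slab of width $w$} is a set $\{|R\ell_a(Z)-b|\le w\}$ in one of the charts.

\begin{lem}\label{SLAB}
If $\Omega$ lies in a slab of width $w$ and has $\varrho$-diameter at most
$r\le CR$, then for all $x\in\Ss^m$,
\[
\ip{T_\Omega e_x}{e_x}\le CR^n\,w\,r^{n-1}.
\]
\end{lem}

\begin{proof}
We integrate \eqref{HEIGHT} over $\Omega$, using \eqref{INCID}. If $|u|<c_0$, the
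integral is at most $CR^ne^{-ck}wr^{2n-1}$, which suffices. Otherwise, complete
$u_1=u/|u|$ to an orthonormal basis $u_1,u_2$ of $\R^2$, and use the variables
$\alpha=RZu_1$ and $\beta=RZu_2$ in $\R^n$. Then
\[
R\ell_a(Z)=A_au_1\cdot\alpha+A_au_2\cdot\beta ,
\]
and $|A_au_2|\ge c$ because $A_a$ has rank two. For fixed $\alpha$, the
admissible $\beta$ therefore have volume at most $Cwr^{n-1}$. The integrand is at
most $CR^n\exp(-c\,|\,|u|\alpha-Rv|^2)$, whose integral in $\alpha$ is $O(R^n)$.
\end{proof}

\section{Disjoint tubes and division algebras}\label{DIVSECT}

For every $n\ge2$ there is a central division algebra $\mathcal D$ of degree $n$
over $\mathbb Q$ with $\mathcal D\otimes\R\simeq\R^{n\times n}$. One may prescribe
the local invariants $1/n$ and $-1/n$ at two primes, and $0$ at all other places
\cite[\S32]{Re}. An order in $\mathcal D$ is a lattice
$\Lambda\subset\R^{n\times n}$. The determinant of a nonzero element of $\Lambda$
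is its reduced norm, which is a nonzero integer. Thus $|\det\lambda|\ge1$, and in
terms of the operator norm,
\begin{equation}\label{SING}
|\lambda y|\ge\|\lambda\|^{1-n}|y|\qquad(0\ne\lambda\in\Lambda,\ y\in\R^n).
\end{equation}

\begin{lem}\label{COLOR}
Let $S\ge1$, and let $\mathcal Z$ be a $1/S$-separated subset of a fixed ball
$\{\|Z\|\le C_0\}$ in $\R^{n\times2}$. Then $\mathcal Z$ can be partitioned into
at most $CS^n$ classes so that distinct $Z,Z'$ in the same class satisfy
\[
|(Z-Z')u|\ge\frac cS\,|u|\qquad\text{for all }u\in\R^2.
\]
\end{lem}

\begin{proof}
Put $H=S^{1/n}$, $C_1=2C_0+2$ and $\eta=\frac12C_1^{1-n}$. Write an $n\times n$
matrix as $(Y_1,Y_2)$, where $Y_1$ consists of the first two columns, and define
\[
\bcal=\{(Y_1,Y_2):\ \|Y_1\|\le\eta H/S,\ \|Y_2\|\le\eta H\}.
\]
This symmetric convex body has volume $cH^{n^2}S^{-2n}=cS^{-n}$. By \eqref{SING},
\begin{equation}\label{SING2}
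0\ne\lambda\in\Lambda,\ \ \|\lambda\|\le C_1H\quad\Longrightarrow\quad
|\lambda y|\ge2\eta\,\frac HS\,|y| .
\end{equation}
Taking $y$ to be the first basis vector shows that $\bcal\cap\Lambda=\{0\}$.

Hence $\frac14\bcal$ injects into the torus $\R^{n\times n}/\Lambda$. A maximal
disjoint family of its translates has at most $CS^n$ members, and the
corresponding translates of $\frac12\bcal$ cover the torus. Assign to each
$Z\in\mathcal Z$ one of the latter translates which contains $(HZ,0)$. This
defines the classes.

If $Z\ne Z'$ lie in the same class, then
\[
(H(Z-Z'),0)=\lambda+Y,\qquad\lambda\in\Lambda,\quad Y\in\bcal,
\]
and $\|\lambda\|\le C_1H$. If $\lambda=0$, then $\|Z-Z'\|\le\eta/S$, contrary to
the separation. So $\lambda\ne0$. Applying both sides to $y=(u,0)$ and using
\eqref{SING2} gives $H|(Z-Z')u|\ge\eta(H/S)|u|$.
\end{proof}

\section{A nested decomposition of the eigenspace}\label{NESTSECT}

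\subsection{Cells}
Let $L_0$ be a large integer, which will be fixed in the proof of Proposition
\ref{NEST} and depends only on $m$. Put $L_{t+1}=L_t^2$, and let $t_*$ be the
largest index with $L_{t_*}\le R^{1/2}$. Thus $L_{t_*}>R^{1/4}$. A \emph{cube of
level $t$} in a chart is a set
\[
Q=\{Z:\ j_aL_t\le R\ell_a(Z)<(j_a+1)L_t,\ \ 1\le a\le2n\},\qquad j_a\in\mathbb Z.
\]
Its \emph{scale} is $L_Q=L_t$, and its center is denoted by $\Pi_Q$. For $s=1,2$ put
\[
Q^{[s]}=\{\Pi\in Q:\ \varrho(\Pi,\gcal\setminus Q)\ge s\sqrt{L_Q}\}.
\]

\begin{defn}
The \emph{cells} form a tree, defined as follows.
\begin{enumerate}
\item The root is $\gcal$. We put $L_\gcal=R$ and $\gcal^{[2]}=\gcal$.
\item The children of the root are, for each $i$, the cubes of level $t_*$ in
the $i$th chart which are contained in $\ucal_i\setminus\bigcup_{j<i}\ucal_j$.
\item The children of a cell $Q$ of level $t\ge1$ are the cubes of level $t-1$ in
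the same chart which are contained in $Q^{[2]}$.
\end{enumerate}
\end{defn}

The children of a cell are disjoint. A cell $Q$ has $\varrho$-diameter at most
$CL_Q$ and measure at most $CL_Q^{2n}$. If $Q'$ is its parent, then
\begin{equation}\label{SCALES}
L_Q^2\le L_{Q'}\le L_Q^4 .
\end{equation}

\subsection{The subspaces}

\begin{prop}\label{NEST}
One can attach to each cell $Q$ a subspace $F_Q\subset\hcal_k$, with orthogonal
projection $P_Q$, so that $F_\gcal=\hcal_k$ and the following hold, with $L=L_Q$.
\begin{enumerate}
\item The spaces attached to the children of $Q$ are mutually orthogonal
subspaces of $F_Q$.
\item $\|p_\Pi P_Q\|\le e^{-\sqrt L}$ for $\Pi\notin Q$.
\item $\|(I-P_Q)p_\Pi\|\le e^{-\sqrt L}$ for $\Pi\in Q^{[2]}$.
\item $\dim F_Q\le CL^{2n}$.
\end{enumerate}
\end{prop}

\begin{proof}
We proceed downward from the root, for which (2)--(4) are clear. In this proof
the constants do not depend on $L_0$. Suppose $F_{Q'}$ has been constructed. Let
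$Q$ be a child of $Q'$, of scale $L$, and put $T=T_{Q^{[1]}}$. Let $\tilde P_Q$ be
the spectral projection of $T$ for the interval $[\frac12,1]$, with range
$\tilde F_Q$. Then $\dim\tilde F_Q\le2\tr T\le CL^{2n}$. By the spectral theorem,
\begin{equation}\label{SPEC}
\|J\tilde P_Q\|\le2\|JT\|,\qquad\|(I-\tilde P_Q)J\|\le2\|(I-T)J\|
\end{equation}
for any operator $J$. Now $I-T=T_{\gcal\setminus Q^{[1]}}$. Moreover $Q^{[1]}$ is
at distance at least $\sqrt L$ from $\gcal\setminus Q$, and $Q^{[2]}$ is at
distance at least $\sqrt L$ from $\gcal\setminus Q^{[1]}$. So \eqref{OVERLAP} gives
\begin{equation}\label{PRELIM}
\|p_\Pi\tilde P_Q\|\le Ce^{-cL}\ \ (\Pi\notin Q),\qquad
\|(I-\tilde P_Q)p_\Pi\|\le Ce^{-cL}\ \ (\Pi\in Q^{[2]}).
\end{equation}

If $\hat Q$ is another child of $Q'$, then \eqref{SPEC} and \eqref{PRELIM} give
\[
\|\tilde P_{\hat Q}\tilde P_Q\|\le2\nu(Q)\sup_{\Pi\in Q}\|\tilde P_{\hat Q}p_\Pi\|
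\le CL^{2n}e^{-cL}.
\]
Since $Q\subset Q'^{[2]}$ and $L_{Q'}\ge L^2$, property (3) for $Q'$ gives in the
same way
\[
\|(I-P_{Q'})\tilde P_Q\|\le CL^{2n}e^{-L}.
\]
By \eqref{SCALES}, $Q'$ has at most $CL^{8n}$ children. Let $\Sigma$ be the
summation map from the external direct sum of their spaces $\tilde F_Q$ to
$\hcal_k$, and put $\Sigma_1=P_{Q'}\Sigma$. The last two estimates imply
\[
\|\Sigma_1-\Sigma\|+\|\Sigma_1^*\Sigma_1-I\|\le\delta:=CL^{10n}e^{-cL}.
\]
For $L_0$ large, $V=\Sigma_1(\Sigma_1^*\Sigma_1)^{-1/2}$ is an isometry into
$F_{Q'}$ with $\|V-\Sigma\|\le C\delta$. Define $F_Q=V\tilde F_Q$. Then (1) holds
for $Q'$, and (4) holds for $Q$. Also $\|P_Q-\tilde P_Q\|\le C\delta$. Together
with \eqref{PRELIM}, this gives (2) and (3) once $L_0$ is so large that
$C\delta+Ce^{-cL}\le e^{-\sqrt L}$ for all $L\ge L_0$.
\end{proof}

We now fix $L_0$, and allow constants to depend on it. Let $W_Q$ be the
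orthogonal complement in $F_Q$ of the spaces attached to the children of $Q$.
For a cell without children, $W_Q=F_Q$. Then
\begin{equation}\label{DECOMP}
\hcal_k=\bigoplus_QW_Q,
\end{equation}
where the sum is orthogonal and includes the root.

\subsection{Pointwise estimates}
For $Q\ne\gcal$ put $D_Q(x)=R\dist(x,\Pi_Q)$.

\begin{lem}\label{POINT}
Let $f\in W_Q$ be a unit vector, and let $L=L_Q$. Then
\begin{equation}\label{GAIN}
|f(x)|^2\le CR^nL^{n-1/8}\qquad(x\in\Ss^m).
\end{equation}
If $Q\ne\gcal$, then for a suitable constant $C_2\ge1$,
\begin{align}
|f(x)-(T_Qf)(x)|&\le CR^{n/2}e^{-cL^{1/8}}&&(x\in\Ss^m),\label{OUT}\\
|f(x)|&\le CR^{n/2}e^{-cD_Q(x)^{1/8}}&&(D_Q(x)\ge C_2L).\label{TUBE}
\end{align}
\end{lem}

\begin{proof}
We use the representation
\begin{equation}\label{REP}
f(x)=\int_\gcal\ip{p_\Pi f}{p_\Pi e_x}\,d\nu(\Pi).
\end{equation}
Suppose $\Pi\notin Q$. Let $Q_1$ be the largest cell, among $Q$ and its
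ancestors, which does not contain $\Pi$. The parent of $Q_1$ contains both $\Pi$
and $\Pi_Q$, so $\varrho(\Pi,\Pi_Q)\le CL_{Q_1}^4$ by \eqref{SCALES}. Since
$f\in F_{Q_1}$, Proposition \ref{NEST}(2) gives
\begin{equation}\label{TAIL}
\|p_\Pi f\|\le e^{-c\varrho(\Pi,\Pi_Q)^{1/8}}\qquad(\Pi\notin Q).
\end{equation}
Outside $Q$ we have $\varrho(\Pi,\Pi_Q)\ge cL$. So \eqref{OUT} follows from
\eqref{REP}, \eqref{TAIL} and \eqref{HEIGHT}.

For \eqref{TUBE}, write $D=D_Q(x)$ and split \eqref{REP} at
$\varrho(\Pi,\Pi_Q)=D/2$. In the inner region $R\dist(x,\Pi)\ge D/2$, so by
\eqref{HEIGHT} its contribution is at most $CR^{n/2}D^{2n}e^{-D^2/8}$. If $C_2$ is
large, the outer region is disjoint from $Q$, and \eqref{TAIL} applies.

It remains to prove \eqref{GAIN}. At level $0$ we have $\nu(Q)\le C$, so it follows
from \eqref{OUT} and \eqref{HEIGHT}. For any other cell, let $L'$ be the scale of
the next level down, so that $L^{1/4}\le L'\le L^{1/2}$. Put
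\[
\Omega=Q\setminus\bigcup_{\hat Q}\hat Q^{[2]},
\]
where $\hat Q$ runs over the children of $Q$. If $\Pi\in\hat Q^{[2]}$, then
$\|p_\Pi f\|\le e^{-\sqrt{L'}}$ by Proposition \ref{NEST}(3), because
$f\perp F_{\hat Q}$. Hence $Q\setminus\Omega$ contributes at most
$CR^{n/2}L^{2n}e^{-\sqrt{L'}}\le CR^{n/2}$ to \eqref{REP}. By \eqref{OUT}, the same
bound holds for $\gcal\setminus Q$. By Cauchy--Schwarz, $\Omega$ contributes at
most $\ip{T_\Omega e_x}{e_x}^{1/2}$.

A point of $\Omega$ which belongs to a child lies within distance $C\sqrt{L'}$ of
a face of that child. These points are covered by $CL/L'$ slabs of width
$C\sqrt{L'}$. A point of $\Omega$ which belongs to no child lies within distance
$CL'$ of a face of $Q$ or, if $Q=\gcal$, of a face of some $\ucal_j$. These points
are covered by a bounded number of slabs of width $CL'$. Lemma \ref{SLAB} now gives
\[
\ip{T_\Omega e_x}{e_x}\le CR^nL^{n-1}\Big(\frac L{\sqrt{L'}}+L'\Big)
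\le CR^nL^{n-1/8}.\qedhere
\]
\end{proof}

\subsection{A basis for each cell}
The point of the next lemma is that its logarithm involves $L_Q$ and not $k$.

\begin{lem}\label{CELLBASIS}
Let $L=L_Q$ and $d_Q=\dim W_Q>0$. Then $W_Q$ has an orthonormal basis
$w_{Q,1},\dots,w_{Q,d_Q}$ with
\[
\|w_{Q,j}\|_{L^\infty}^2\le C\,\frac{R^nL^{n-1/8}\log L}{d_Q}.
\]
\end{lem}

\begin{proof}
Let $a_x$ be the projection of $e_x$ onto $W_Q$. By \eqref{GAIN},
$\|a_x\|^2\le CR^nL^{n-1/8}$. We claim that $\{a_x:x\in\Ss^m\}$ can be covered by
$L^C$ balls of radius $CR^{n/2}L^{-n}$. Granting this, take the centers in the set
itself, and apply Lemma \ref{RANDOM} to them. Since $d_Q\le CL^{2n}$, the square of
the radius is at most $CR^nL^{n-1/8}/d_Q$, and the lemma follows.

For the root, $L=R$. The claim then follows from Bernstein's inequality, which
gives $\|e_x-e_{x'}\|\le Ck\sqrt{d_k}\,|x-x'|$.

Let $Q\ne\gcal$. By \eqref{TUBE}, a single ball about $0$ contains all $a_x$ with
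$D_Q(x)\ge C_2L$. For arbitrary $x,x'$, \eqref{OUT} gives
\begin{equation}\label{DIFF}
\|a_x-a_{x'}\|\le CL^{2n}\sup_{\Pi\in Q}\|p_\Pi(e_x-e_{x'})\|+CR^{n/2}L^{-n}.
\end{equation}
Rotate so that $\Pi_Q=\R^2\times\{0\}$, and put $\delta=CL/R$, which is small. The
remaining points have the form
\[
x=\big(\sqrt{1-|y|^2}\,(\cos\theta,\sin\theta),\,y\big),\qquad
\theta\in[0,2\pi],\quad|y|\le\delta .
\]
Each $\Pi\in Q$ is the graph of a matrix $Z$ with $\|Z\|\le\delta$. The columns of
$\binom IZ(I+Z^TZ)^{-1/2}$ form a frame of $\Pi$, for which
$z=((1,i)+O(\delta^2),\,O(\delta))$. Thus $z\cdot x=e^{i\theta}q(\theta,y)$, where
\[
|q|\le1,\qquad|\partial_\theta q|\le C\delta^2,\qquad|\partial_yq|\le C\delta .
\]
Since $\psi_z=c_ke^{ik\theta}q^k$, we obtain
\begin{align*}
\|p_\Pi(e_x-e_{x'})\|&=\sqrt2\,|\psi_z(x)-\psi_z(x')|\\
&\le CR^{n/2}\big(|e^{ik\theta}-e^{ik\theta'}|+L^2|\theta-\theta'|+L\,|Ry-Ry'|\big).
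\end{align*}
The triple $(e^{ik\theta},\theta,Ry)$ ranges over a set of diameter $CL$ in
$\R^{n+3}$. Divide this set into $L^C$ pieces of diameter $L^{-3n-2}$. By
\eqref{DIFF}, the vectors $a_x$ belonging to each piece lie in one ball of the
required radius.
\end{proof}

\section{Completion of the proof of Theorem \ref{MAIN}}\label{MAINSECT}

In this section, costs are measured in the sup norm. By Lemma \ref{CELLBASIS},
$W_\gcal$ has a basis of cost at most $CR^{2n-1/8}\log R$.

Fix a level $t$ and a chart, and put $L=L_t$. The matrices $Z_Q$ at the centers of
the cells of this level in this chart are $cL/R$-separated. Lemma \ref{COLOR}
divides these cells into at most $C(R/L)^n$ classes. We claim that each class
$\ccal$ satisfies
\begin{equation}\label{COUNT}
\#\{Q\in\ccal:\ D_Q(x)\le rL\}\le Cr^n\qquad(x\in\Ss^m,\ r\ge1).
\end{equation}
Write $x=g(u,v)$ as in \eqref{INCID}. If $|u|\ge c_0$, the points $RZ_Qu\in\R^n$
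are $cL$-separated, and those counted in \eqref{COUNT} lie within $CrL$ of $Rv$.
This gives the claim. If $|u|<c_0$, then by \eqref{FAR} the set is empty unless
$r\ge cR/L$. In that case we use $\#\ccal\le C(R/L)^n$, which follows from the
same separation for any fixed unit vector.

For $1\le j\le CL^{2n}$, consider the orthonormal system
\begin{equation}\label{SYSTEM}
\{w_{Q,j}:\ Q\in\ccal,\ d_Q\ge j\}.
\end{equation}
At a given point $x$, a bounded number of the cells have $D_Q(x)<C_2L$. For these
we use Lemma \ref{CELLBASIS} and $d_Q\ge j$. For the others we use \eqref{TUBE},
together with \eqref{COUNT} for dyadic $r$. The result is
\begin{align*}
\sum_{Q\in\ccal,\ d_Q\ge j}|w_{Q,j}(x)|
&\le C\Big(\frac{R^nL^{n-1/8}\log L}j\Big)^{1/2}
+CR^{n/2}\sum_{s\ge0}2^{sn}e^{-c(2^sL)^{1/8}}\\
&\le C\Big(\frac{R^nL^{n-1/8}\log L}j\Big)^{1/2},
\end{align*}
where the last step uses $j\le CL^{2n}$. By Lemma \ref{FOURIER}, the span of
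\eqref{SYSTEM} has an orthonormal basis of cost at most
$CR^nL^{n-1/8}(\log L)/j$.

Now sum over $j$, over the classes and over the charts. The sum of the spaces
$W_Q$ of level $t$ has an orthonormal basis of cost at most
\[
C\Big(\frac R{L_t}\Big)^nR^nL_t^{n-1/8}(\log L_t)^2
=CR^{2n}L_t^{-1/8}(\log L_t)^2 .
\]
Since $L_t=L_0^{2^t}$, the sum over $t$ is $O(R^{2n})$. By \eqref{DECOMP},
$\hcal_k$ has an orthonormal basis of cost at most $CR^{2n}\le Cd_k$. Lemma
\ref{HAAR} converts it into an orthonormal basis whose elements all have sup norm
at most $C_m$. \qed

\section{Proof of Theorem \ref{FLAT}}\label{FLATSECT}

In this section all constants are absolute.

\subsection{Choosing one vector}

\begin{lem}\label{ONE}
There is $q_0$ with the following property. Let $q\ge q_0$, and let $(b_i)$ be a
finite family in $\F^q$ satisfying \eqref{BESSEL} with constant $B'\ge2$. Then
there is a random unit vector $w\in\F^q$ such that, surely,
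\[
|\ip w{b_i}|^2\le\frac{C\log B'}q\quad\text{for all }i,
\]
and
\[
\E|\ip wa|^2\ge\frac{|a|^2}{5q}\quad\text{for all }a\in\F^q .
\]
\end{lem}

\begin{proof}
The complex case follows from the real case in $\R^{2q}$, applied to the vectors
$b_i$ and $\sqrt{-1}\,b_i$. So let $\F=\R$, and discard any zero vectors. Define a
convex function $v$ by $v(s)=0$ for $s\le0$, $v(s)=s^3/(1-s)$ for $0<s<1$, and
$v(s)=+\infty$ for $s\ge1$. For $K\ge2$ put $V(t)=v(|t|-K+1)$. Let $u\in\R^q$ have
density proportional to $e^{-\Phi}$, where
\[
\Phi(u)=\tfrac12|u|^2+\sum_iV(\ip u{b_i}).
\]
This density is even, of class $C^2$, and supported where $|\ip u{b_i}|\le K$ for
all $i$.

The variable $t=\ip u{b_i}$ has density proportional to
$e^{-V(t)}e^{-t^2/(2|b_i|^2)}$ times a marginal of an even log-concave function.
By Pr\'ekopa's theorem this marginal is even and log-concave, hence nonincreasing
in $|t|$. Since $|b_i|\le1$, we can write the density as
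$e^{-V(t)}e^{-t^2/2}\kappa(t)$, with $\kappa$ even and nonincreasing in $|t|$.
Integrating over $[-1,1]$ shows that $\kappa(1)\le C$. The function $V''e^{-V}$ is
bounded independently of $K$, and is supported in $K-1\le|t|\le K$. Therefore
\[
\E\,V''(\ip u{b_i})\le Ce^{-(K-1)^2/2}.
\]
Choose $K\le C\sqrt{\log B'}$ so that the right side is at most $1/B'$. Then
\eqref{BESSEL} gives $\E\,\partial_a^2\Phi\le2|a|^2$ for every $a$. Integration by
parts yields
\[
\E[\ip ua\,\partial_a\Phi]=|a|^2,\qquad\E(\partial_a\Phi)^2=\E\,\partial_a^2\Phi .
\]
By Cauchy--Schwarz we obtain the Cram\'er--Rao bound
\begin{equation}\label{CR}
\E\ip ua^2\ge\tfrac12|a|^2 .
\end{equation}

Since $\nabla^2\Phi\ge I$, the Brascamp--Lieb inequality \cite{BrL} gives
$\operatorname{Var}f\le\E|\nabla f|^2$ for smooth $f$. Applied to $\ip ua$,
$\ip ua^2$ and $|u|^2$, it shows that
\[
\E\ip ua^2\le|a|^2,\qquad\E\ip ua^4\le5|a|^4,\qquad\operatorname{Var}|u|^2\le4q .
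\]
In particular $\E|u|^2\in[q/2,q]$. So the event $q/4\le|u|^2\le2q$ has probability
at least $1-64/q$. Let $w$ be $u/|u|$ conditioned on this event. Then
$|\ip w{b_i}|\le2K/\sqrt q$. By \eqref{CR} and Cauchy--Schwarz,
\[
\E\ip wa^2\ge\frac1{2q}\Big(\frac12-\frac{8\sqrt5}{\sqrt q}\Big)|a|^2
\ge\frac{|a|^2}{5q}
\]
for $q$ large.
\end{proof}

\subsection{Halving the dimension}
We may assume that $N$ is large. We may also discard all $a_i$ with
$|a_i|\le N^{-1/2}$, for which the conclusion is automatic. Since
$\sum_i|a_i|^2\le BN$, at most $BN^2$ vectors remain. If $B\ge N$, the theorem now
follows from Lemma \ref{RANDOM}. So assume $B<N$; there are then at most $N^3$
vectors. We measure costs in the seminorm $\|u\|_*=\max_i|\ip u{a_i}|$, and write
$P_E$ for the orthogonal projection onto a subspace $E$.

\begin{lem}\label{HALF}
Let $E\subset\F^N$ have dimension $q\ge\sqrt N$. Suppose that
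$|P_Ea_i|^2\le\rho$ for all $i$, where $N^{-1}\le\rho\le1$. Then $E$ contains an
orthonormal system of $\lfloor q/2\rfloor$ vectors, of cost at most
$C\rho\log(B/\rho)$, whose orthogonal complement $E'$ in $E$ satisfies
$|P_{E'}a_i|^2\le0.93\rho$ for all $i$.
\end{lem}

\begin{proof}
Put $E_0=E$ and $J=\lfloor q/2\rfloor$. For $j<J$, apply Lemma \ref{ONE} in $E_j$ to
the vectors $\rho^{-1/2}P_{E_j}a_i$, with $B'=B/\rho$. This gives a random unit
vector $w_j$, and we let $E_{j+1}$ be its orthogonal complement in $E_j$. Surely,
\[
\|w_j\|_*^2\le\Delta:=\frac{C\rho\log(B/\rho)}q ,
\]
which gives the bound on the cost.

Fix $i$, and put $\sigma=1-\frac1{5q}$. By Lemma \ref{ONE},
$Y_j=\sigma^{-j}|P_{E_j}a_i|^2$ is a supermartingale. It satisfies $Y_0\le\rho$ and
$|Y_{j+1}-Y_j|\le C\Delta$. Azuma's inequality gives
\[
\mathbb P(Y_J>1.02\rho)\le\exp\Big(-\frac{c\rho^2}{q\Delta^2}\Big)
\le\exp\Big(-\frac{c\sqrt N}{\log^2N}\Big)<N^{-3}.
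\]
So for some outcome, $Y_J\le1.02\rho$ for every $i$. Finally,
$1.02\,\sigma^J\le0.93$ for $q$ large.
\end{proof}

\subsection{Conclusion}
Apply Lemma \ref{HALF} repeatedly, starting from $E=\F^N$ and taking
$\rho=0.93^\ell$ at the $\ell$th step, $\ell=0,1,\dots$. Stop when the dimension falls
below $\sqrt N$. This takes between $\frac12\log_2N$ and $\log_2N$ steps, so
$\rho\ge N^{-1}$ throughout. The total cost so far is at most
\[
C\sum_{\ell\ge0}0.93^\ell(\ell+\log B)\le C\log B .
\]
The remaining subspace $E$ satisfies $|P_Ea_i|^2\le N^{-1/20}$. By Lemma
\ref{RANDOM}, it has a basis of cost at most $CN^{-1/20}\log N\le C$. Thus $\F^N$
has an orthonormal basis of cost at most $C\log B$, and Lemma \ref{HAAR} finishes
the proof. \qed

\section{The complex domain: Proof of Theorems \ref{LINE} and \ref{HUSTHEO}}

\subsection{Line bundles}
Let $n=\dim_\C X$. For $k$ large, $N=\dim H^0(X,\lcal^k)\asymp k^n$, and as before
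we may ignore finitely many $k$. Near any point $x$ there are holomorphic
coordinates $\xi$ centered at $x$ and a local frame of $\lcal$ whose squared length is
$1+O(|\xi|^2)$, uniformly in $x$. On balls of radius $O(k^{-1/2})$, the length of a
section $s$ of $\lcal^k$ is therefore comparable to the modulus of the holomorphic
function which represents it. The mean value and Cauchy inequalities give
\[
|s(x)|^2\le Ck^n\int_{B(x,k^{-1/2})}|s|^2,\qquad
|\nabla s(x)|\le Ck^{1/2}\sup_X|s| .
\]
Let $\{x_i\}$ be a maximal $\eta k^{-1/2}$-separated set, with $\eta$ small and
fixed. The two estimates imply
\begin{equation}\label{SAMPLE}
\sum_i|s(x_i)|^2\le C_3k^n\|s\|_{L^2}^2,\qquad\sup_X|s|\le2\max_i|s(x_i)| .
\end{equation}
Choose sections $a_i$ with $|\ip s{a_i}|=(C_3k^n)^{-1/2}|s(x_i)|$ for all $s$. They
satisfy \eqref{BESSEL} with $B=2$. Theorem \ref{FLAT} gives an orthonormal basis with
\[
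\sup_X|s_j|\le2(C_3k^n)^{1/2}\,CN^{-1/2}\le C .
\]
This proves Theorem \ref{LINE}. \qed

\subsection{Husimi distributions}
Let $m\ge2$ and $n=m-1$. The oriented great circles form the quadric
$X=\{z\cdot z=0\}\subset\C P^m$, of complex dimension $n$. We represent its points
by vectors with $|z|^2=2$, and write $dz$ for its invariant probability measure.
For $\phi\in\hcal_k$, the function $s_\phi(z)=\int_{\Ss^m}\phi\,\psi_z$ is a
homogeneous polynomial of degree $k$ in $z$, that is, a section of
$\mathcal O(k)\to X$. By Schur's lemma,
\begin{equation}\label{SCHUR}
\phi=d_k\int_X\overline{s_\phi(z)}\,\psi_z\,dz,\qquad
\|s_\phi\|_{L^2(X)}^2=d_k^{-1}\|\phi\|^2 .
\end{equation}
Let $\{z_i\}$ be a net as in \eqref{SAMPLE}. Since $d_k\asymp k^n$, the real and
imaginary parts of the $\psi_{z_i}$ satisfy \eqref{BESSEL} in $\hcal_k$, with $B$
independent of $k$. Theorem \ref{FLAT} and \eqref{SAMPLE} give an orthonormal basis
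of $\hcal_k$ whose elements satisfy
\begin{equation}\label{BEAMFLAT}
\sup_X|s_\phi|\le Cd_k^{-1/2}.
\end{equation}

Fix $\tau>0$, and let constants depend on $\tau$. The points of $\partial M_\tau$ are
\[
\zeta=\cosh\tau\,x+i\sinh\tau\,\xi=\tfrac12(e^\tau w+e^{-\tau}\bar w),\qquad w=x+i\xi,
\]
where $(x,\xi)$ is an orthonormal pair. Let $\theta_1,\theta_2$ be the principal
angles between the planes of $z$ and $w$, and put
$A=\frac12(\cos\theta_1+\cos\theta_2)$. By \eqref{ANGLES}, the larger of
$|z\cdot w|/2$ and $|z\cdot\bar w|/2$ equals $A$, and the smaller is at most $1-A$. So
\[
|z\cdot\zeta|\le e^\tau A+e^{-\tau}(1-A)\le e^\tau\big(1-c(\theta_1^2+\theta_2^2)\big),
\]
and hence $\int_X|z\cdot\zeta|^k\,dz\le Ce^{k\tau}k^{-n}$. Continuing \eqref{SCHUR}
analytically, and using \eqref{BEAMFLAT} and $c_k\asymp k^{n/4}$, we get
\[
|\phi^\C(\zeta)|^2\le C\,d_k\,c_k^2\,e^{2k\tau}k^{-2n}\le Ce^{2k\tau}k^{-n/2}.
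\]

On the other hand, by Schur's lemma $\|\phi^\C\|_{L^2(\partial M_\tau)}$ is the same for
all unit vectors of $\hcal_k\otimes\C$, so we may compute it for $\psi_z$. When the
oriented plane of $\bar w$ is within $ck^{-1/2}$ of that of $z$, we have
$|z\cdot\zeta|\ge e^\tau(1-1/k)$. These $\zeta$ have measure at least $ck^{-n}$. Thus
\[
\|\phi^\C\|^2_{L^2(\partial M_\tau)}\ge c\,e^{2k\tau}k^{-n/2},
\]
in agreement with the general norm asymptotics of \cite{Z}. Dividing the last two
estimates proves Theorem \ref{HUSTHEO}. \qed

\section{Appendix}

\subsection{Changes of basis}
We record three known devices, with their proofs.

\begin{lem}[Olevskii's construction]\label{HAAR}
Let $\|\cdot\|_*$ be a seminorm on $\F^N$, and let $A>0$. If some orthonormal basis
$\{u_j\}$ has cost at most $A^2N$, then there is an orthonormal basis all of whose
elements have seminorm at most $14A$.
\end{lem}

\begin{proof}
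Call $u_j$ large if $\|u_j\|_*>4A$, and small otherwise. At most $N/16$ of the vectors
are large. For a large $u_j$, let $q_j$ be the least power of two which is at least
$\|u_j\|_*^2/(16A^2)$. Then $\sum q_j\le N/8$. So we may assign to the large vectors
disjoint sets of $q_j-1$ small vectors.

The Haar matrix of order $q=2^s$ is the orthogonal matrix whose columns are the
normalized constant function and the Haar functions on $\{1,\dots,q\}$. Each row has
first entry $q^{-1/2}$. Its other nonzero entries have moduli $2^{-r/2}$, one for each
$r=1,\dots,s$. Apply the Haar matrix of order $q_j$ to the group formed by $u_j$,
placed first, and its small vectors. The resulting orthonormal vectors have seminorm
at most
\[
q_j^{-1/2}\|u_j\|_*+4A\sum_{r\ge1}2^{-r/2}\le14A .
\]
The unassigned small vectors are left unchanged.
\end{proof}

\begin{lem}\label{RANDOM}
Given $p\ge1$ vectors $a_i\in\F^q$ with $|a_i|^2\le\rho$, there is an orthonormal basis
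$\{w_j\}$ of $\F^q$ with $|\ip{w_j}{a_i}|^2\le C\rho\,q^{-1}\log(2pq)$ for all $i,j$.
\end{lem}

\begin{proof}
Each vector of a Haar distributed basis is uniform on the unit sphere. So
$\mathbb P(|\ip{w_j}{a_i}|^2>t\rho/q)\le Ce^{-ct}$. Take a union bound over $i$ and $j$.
\end{proof}

\begin{lem}\label{FOURIER}
The span of orthonormal real functions $u_1,\dots,u_q$ has a real orthonormal basis
whose cost in the sup norm is at most $2\sup_x\big(\sum_a|u_a(x)|\big)^2$.
\end{lem}

\begin{proof}
Apply the Hartley matrix, with entries
$q^{-1/2}\big(\cos\frac{2\pi ab}q+\sin\frac{2\pi ab}q\big)$. It is orthogonal, and its
entries have modulus at most $\sqrt{2/q}$.
\end{proof}

\subsection{Notation}
\begin{enumerate}
\item $n=m-1$, $R=\sqrt k$, and $d_k=\dim\hcal_k\asymp R^{2n}$.
\item $\gcal$, $\varrho$, $\nu$: the space of great circles, with its rescaled
distance and measure.
\item $\psi_z$, $p_\Pi$, $T_\Omega$: Gaussian beams, their projections, and Toeplitz
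operators (Section \ref{BEAMSECT}).
\item $Q$, $L_Q$, $F_Q$, $W_Q$: cells, their scales, and their subspaces (Section
\ref{NESTSECT}).
\item $D_Q(x)$: the rescaled distance from $x$ to the central plane of $Q$.
\end{enumerate}

\end{document}
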